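\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\case}[1]{\smallskip\noindent{\sc #1}:}

\title{The Oberwolfach problem in dense graphs:\\
the degree threshold for variable cycle lengths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Oberwolfach problem asks for a decomposition of the complete graph into
copies of a prescribed 2-factor $F$. We determine asymptotically how far the
degree of the host graph can be lowered. Suppose that $F$ has order $n$, has $q$
odd cycles, and has at least $\eps n$ vertices on cycles of length at least 5. We
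prove that, for $n$ large, every regular graph of order $n$ and even degree at
least $\frac{n^2}{2(n-q)}+\eps n$ decomposes into copies of $F$. The main term is
best possible, and the hypothesis on cycles of length at least 5 cannot be
omitted. The factors may also differ from one another, and the same bound holds
for the directed Oberwolfach problem in symmetric digraphs.

In particular, degree $(\frac12+o(1))n$ suffices for every bipartite $F$ that does
not consist almost entirely of 4-cycles.
\end{abstract}

\section{Introduction}

In Ringel's Oberwolfach problem of 1967, $n$ guests dine repeatedly at round
tables of prescribed sizes, and every two of them are to be neighbours exactly
once. The tables form a 2-regular graph $F$ of order $n$, and a schedule is a
decomposition of $K_n$ into copies of $F$. The problem is settled for tables of
equal size \cite{ASSW}, for two tables \cite{Tra}, for $n\le100$ \cite{Mes}, and
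for all sufficiently large $n$ \cite{GJKKO}. Kadri and \v{S}ajna \cite{KaSa} gave
a recursive construction for the directed version with variable cycle lengths;
see \cite{BDL,HL} for later progress.

Recursive constructions such as that of \cite{KaSa} require 2-factorizations of
what is left of the complete graph once some factors have been removed. So does
any attempt to finish a partly arranged schedule. One therefore wants to know
which degree guarantees that an \emph{arbitrary} regular graph decomposes into
copies of $F$. For a single table, Csaba, K\"uhn, Lo, Osthus and Treglown gave
the answer.

\begin{theo}[\cite{CKLOT}]\label{thm:ham}
For $n$ large, every regular graph of order $n$ and even degree at least
$\lfloor n/2\rfloor$ decomposes into Hamilton cycles.
\end{theo}

For general $F$, decompositions exist in almost complete regular graphs
\cite{GJKKO} and in dense quasirandom ones \cite{KeSt}. Glock, Joos, Kim, K\"uhn
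and Osthus \cite{GJKKO} conjectured that even degree $(\frac34+o(1))n$ always
suffices, and suggested $\frac23$ in place of $\frac34$ when $F$ is bipartite.
The theorem of Condon, Kim, K\"uhn and Osthus \cite{CKKO}, together with the proof
of Nash-Williams' conjecture by Delcourt and Postle \cite{DP}, gives approximate
answers.

\begin{theo}[\cite{CKKO,DP}]
In a regular graph of order $n$ and degree at least $(\frac34+o(1))n$, edge-disjoint
copies of any given 2-factor cover all but $o(n^2)$ edges. If the 2-factor has
$o(n)$ odd cycles, then degree $(\frac12+o(1))n$ suffices.
\end{theo}

Thresholds have also been studied for decompositions into cycles of one length
that need not be grouped into 2-factors: see \cite{BKLO} for even lengths, and
\cite{BDHMM,GH,HHW} for odd lengths.

In this paper we find the threshold for an exact decomposition as a function of
$F$. If $F$ is a 2-regular graph of order $n$ with $q$ odd cycles, put
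$$\tau(F)=\frac{n}{2(n-q)},$$
so that $\frac12\le\tau(F)\le\frac34$. Call $F$ \emph{$\eps$-admissible} if at least
$\eps n$ of its vertices lie on cycles of length at least 5.

\begin{theo}\label{thm:main}
For every $\eps>0$ there is an $n_0$ with the following property. Let $G$ be a
$d$-regular graph of order $n\ge n_0$, with $d$ even. Let $F_1,\ldots,F_{d/2}$ be
$\eps$-admissible 2-regular graphs of order $n$ such that $d\ge(\tau(F_c)+\eps)n$
for all $c$. Then $G$ decomposes into copies of $F_1,\ldots,F_{d/2}$.
\end{theo}

Section~\ref{sec:lower} shows that $\tau(F)$ cannot be lowered for any $F$ with
$q\ne1$, and that the theorem is false without admissibility. Thus the threshold
depends only on the number of odd cycles, and not on their lengths. This is the
analogue for decompositions of El-Zahar's conjecture, proved for large $n$ by
Abbasi \cite{Abb}, by which minimum degree $(n+q)/2$ forces one copy of $F$. Two
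special cases are immediate.

\begin{cor}
Let $\eps>0$ and let $n$ be large.
\begin{enumerate}[(a)]
\item Let $\ell\ge5$ divide $n$. Every regular graph of order $n$ and even degree
$d$ has a resolvable decomposition into $\ell$-cycles, provided that
$d\ge(\frac12+\eps)n$ if $\ell$ is even, and $d\ge(\frac{\ell}{2\ell-2}+\eps)n$ if
$\ell$ is odd.
\item Let $n$ be odd and let $F$ be $\eps$-admissible of order $n$. Any collection
of at most $\frac12(1-\tau(F)-\eps)n-1$ edge-disjoint 2-factors of $K_n$ can be
completed to a 2-factorization by copies of $F$.
\end{enumerate}
\end{cor}

In the directed problem the degree may have either parity. Write $G^\ast$ for the
digraph obtained from $G$ by replacing each edge with two opposite arcs.

\begin{theo}\label{thm:directed}
For every $\eps>0$ and all large $n$, the following holds. Let $F$ be a directed
2-factor of order $n$ without 2-cycles whose underlying graph is
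$\eps$-admissible. If $G$ is a $d$-regular graph of order $n$ and
$d\ge(\tau(F)+\eps)n$, then $G^\ast$ decomposes into copies of $F$.
\end{theo}

The proofs use an absorber, in the sense of the robustly decomposable graphs of
K\"uhn and Osthus \cite{KO}. Its core is an omni-absorber, a notion from
\cite{DPref}, built from gadgets akin to the switchers of \cite{GKLMO}. The main
new ingredients are a sharp fractional theorem for arbitrary mixtures of cycle
lengths, and gadgets for spanning 2-factors that need only degree above $n/2$.

Section~\ref{sec:pre} collects the prerequisites, and Section~\ref{sec:lower} gives
the lower bounds. We solve the fractional problem in Section~\ref{sec:frac}. The
embedding lemmas of Section~\ref{sec:pool} turn this into an approximate solution
in Section~\ref{sec:approx}. Section~\ref{sec:abs} constructs the gadgets, and
Section~\ref{sec:main} completes the proofs.

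\section{Prerequisites}\label{sec:pre}

An \emph{oriented subgraph} of $G$ is an orientation of a subgraph of $G$. Its
degrees, and its deletion from $G$, refer to the underlying graph. A digraph is
\emph{$r$-regular} if all its indegrees and outdegrees equal $r$. We write $uv$ for
the arc from $u$ to $v$. The cycles of every 2-factor $F_c$ are regarded as
directed. We call the index $c$ a \emph{colour} and the vertices of $F_c$
\emph{positions}.

We write $\alpha\ll\beta$ to mean that $\alpha$ is small enough in terms of $\beta$
and the constants to its right. ``With high probability'' (whp) always refers to
Chernoff's bound and a union bound over polynomially many events. This includes
sums of indicators whose conditional probabilities, given the past, are bounded
below.

Two observations are used constantly. If a graph of order $n$ has minimum degree
at least $(\frac12+\eps)n$, then any two vertices have at least $2\eps n$ common
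neighbours. Also, changing the order of $F$ and its number of odd cycles by at most
$\gamma n$ changes $\tau(F)$ by $O(\gamma)$.

A \emph{fractional triangle decomposition} gives non-negative weights to the
triangles of a graph so that each edge receives total weight 1.

\begin{theo}[\cite{DP}]\label{thm:DP}
Every graph of order $n$ and minimum degree at least $3n/4$ has a fractional
triangle decomposition.
\end{theo}

The next two statements are special cases of results in the papers cited.

\begin{theo}[\cite{CKO}]\label{thm:reg}
Let $1/n\ll\xi\ll\eps$ and $D\ge(\frac12+\eps)n$. Every graph of order $n$ with all
degrees in $[D,D+\xi n]$ has a regular spanning subgraph of degree at least
$D-\eps n$.
\end{theo}

\begin{theo}[\cite{EGJ}]\label{thm:EGJ}
Let $1/\Delta\ll\eta,1/k,1/C$. Let $\mathcal H$ be a $k$-uniform hypergraph with at
most $\Delta^C$ edges, maximum degree at most $\Delta$, and maximum codegree at most
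$\Delta^{1/2}$. Suppose that at most $\Delta^C$ non-negative weight functions
$\omega$ on $E(\mathcal H)$ are given, each with
$\omega(E(\mathcal H))\ge\Delta^{3/2}\max_e\omega(e)$. Then $\mathcal H$ has a
matching $M$ with $\omega(M)\ge(1-\eta)\omega(E(\mathcal H))/\Delta$ for each of
them.
\end{theo}

We also use Szemer\'edi's regularity lemma with its counting lemma, and the
classical theorems of Dirac, Ore and K\"onig. Flows on a graph may be negative,
relative to a fixed direction of each edge. The \emph{size} of a flow is its largest
absolute value.

\begin{lemma}\label{lem:flows}
\begin{enumerate}[(a)]
\item For positive integers $b$ and $M$, an integer circulation of size at most
$bM$ is a sum of $b$ integer circulations of size at most $M$.
\item For every $m$ there is a multigraph on $m$ vertices, with degrees bounded by
an absolute constant, in which every $\{0,\pm1\}$-valued vertex function with sum
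zero is the net outflow of an integer flow of size at most 1.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Call the circulation $f$. By the integrality of network flows, there is an
integer circulation $f'$ with $\lfloor f/b\rfloor\le f'\le\lceil f/b\rceil$. Then
$f'$ has size at most $M$ and $f-f'$ has size at most $(b-1)M$. Apply induction.

(b) Take a bounded-degree expander \cite{HLW}. Repeat each edge a bounded number of
times, so that at least $|J|$ edges leave every set $J$ of at most $m/2$ vertices.
Apply the max-flow min-cut theorem.
\end{proof}

\section{Lower bounds: special graphs}\label{sec:lower}

The first construction follows the usual extremal example for Nash-Williams'
conjecture.

\begin{prop}
Let $F$ be a 2-regular graph of order $n$ with $q\ne1$ odd cycles, and let $d$ be
even with $2\le d\le\tau(F)n-4$. Then there is a $d$-regular graph $G$ of order $n$
such that neither $G$ nor $G^\ast$ decomposes into copies of $F$.
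\end{prop}

\begin{proof}
If $q=0$, take two $d$-regular components of odd orders, each within 1 of $n/2$.

Let $q\ge2$, $m=\lfloor n/2\rfloor$ and $c=2\lfloor m/2\rfloor\ge(n-3)/2$. Take a
$d$-regular circulant on $\ZZ_{2m}$ whose connection set has $\min\{c,d\}$ odd
elements, including $\pm1$. If $n$ is odd, delete a matching of $d/2$ edges of
difference 1 and join its ends to a new vertex.

Every odd cycle contains the new vertex or an edge of even difference, and there
are $m\max\{d-c,0\}$ such edges. A decomposition of $G$ or $G^\ast$ therefore needs
$(q-1)d\le n(d-c)$. Hence $d\ge\frac{n(n-3)}{2(n-q+1)}>\tau(F)n-4$, where the last
step uses $q\le n/3$.
\end{proof}

The second is a regular form of the example for 4-cycles in \cite{BKLO}. It shows
that admissibility is needed, since a $C_4$-factor has $\tau=\frac12$.

\begin{prop}\label{prop:C4}
For $m\ge12$ divisible by 4, there is a $(2m-4)$-regular graph of order $3m$ with
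no decomposition into 4-cycles.
\end{prop}

\begin{proof}
Take disjoint $m$-sets $V_1,V_2,V_3$. For $i=1,3$, put $K_m$ minus a perfect
matching on $V_i$, and put $K_{m,m}$ minus two disjoint perfect matchings between
$V_i$ and $V_2$. Choose an edge $aa'$ in $V_1$, distinct $x,x'\in V_2$ with $ax$ and
$a'x'$ non-edges, and a non-edge $bb'$ in $V_3$ with $bx$ and $b'x'$ edges. Replace
$aa',bx,b'x'$ by $bb',ax,a'x'$. The graph is still regular, and $V_1$ now spans an
odd number of edges. But $V_2$ is independent and no edge joins $V_1$ to $V_3$, so
every 4-cycle has an even number of edges inside $V_1$.
\end{proof}

\section{A fractional solution}\label{sec:frac}

\begin{theo}\label{thm:frac}
Let $F$ be a 2-regular graph of any order $N$. Let $G$ be a $d$-regular graph of
order $n$ with $d>n/2$ and $d\ge\tau(F)n$. Then there is a random homomorphism
from $F$ to $G$ under which each edge of $G$ is the image of $N/|E(G)|$ edges of
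$F$ in expectation.
\end{theo}

As in \cite{BDHMM}, odd cycles are folded onto triangles. We argue in the dual, with
real weights $w$ on $E(G)$. For a subgraph $T$, write $w(T)$ for its total weight.
Put $\delta=d/n$. For $\frac12<\delta<\frac34$ define
$$\kappa=\frac{3-4\delta}{2\delta-1},\qquad\text{so that}\qquad
\frac1{\kappa+3}=1-\frac1{2\delta}.$$
The next two lemmas concern the following situation. There are a number
$\phi_0\ge0$ and numbers $\phi_v\ge\phi_0$, for $v\in V(G)$, such that
$$w(uv)\ge-\min\{\phi_u,\phi_v\}\quad\text{and}\quad w(T)\ge g(\phi_v)
\eqno(\star)$$
for all edges $uv$, all triangles $T$ and all $v\in V(T)$, where
$$g(t)=\kappa\phi_0+\max\{\kappa,2\}(t-\phi_0).$$
Note that $g(t)\ge\kappa t$ for $t\ge\phi_0$, and that $g(t)/2-t$ is
non-decreasing.

\begin{lemma}\label{lem:low}
If $\frac12<\delta\le\frac23$, then $(\star)$ implies $w(G)\ge0$.
\end{lemma}

\begin{proof}
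Here $\kappa\ge1$. Write $g_v=g(\phi_v)$. Choose real numbers $p_v$ with maximum sum
subject to
$$p_u+p_v\le w(uv)\quad(uv\in E(G)),\qquad p_v\le g_v/2+\phi_v\quad(v\in V(G)).$$
By linear programming duality, the tight constraints can be given non-negative
weights so that those involving any one vertex have total weight 1. Hence there is
a random pair $e=(x,x')$, with each of $x,x'$ uniform on $V(G)$, that is always of
one of two kinds. Writing $A_e=p_x+p_{x'}$, it is either an \emph{edge}, with
$A_e=w(xx')$, or a \emph{loop} $x=x'$, with $A_e=g_x+2\phi_x$.

Put $\phi_e=\max\{\phi_x,\phi_{x'}\}$, $g_e=g(\phi_e)$ and
$\bar g_e=(g_x+g_{x'})/2$, and define $b_e$ by
$$(\kappa+1)b_e=\max\{g_e-A_e,\ (\bar g_e+A_e)/2\}.$$
Call $e$ \emph{heavy} if the second term attains the maximum, and \emph{light}
otherwise. Loops are heavy. We have
\begin{equation}\label{eq:b}
\phi_e/4\le b_e\le g_e/\kappa\qquad\text{and}\qquad b_e\ge-A_e.
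\end{equation}
Indeed, averaging the two terms with weights $\frac13,\frac23$ gives
$(\kappa+1)b_e\ge(g_e+\bar g_e)/3\ge\kappa\phi_e/2$. The other two bounds follow
from $-\phi_e\le A_e\le g_e+2\phi_e$ and $g_e\ge\kappa\phi_e$. Moreover, for edges
and loops alike, $(\star)$ shows that every common neighbour $y$ of $x$ and $x'$
satisfies
\begin{equation}\label{eq:cherry}
w(xy)+w(x'y)\ge g_e-A_e.
\end{equation}

Let $f=(y,y')$ be an independent copy of $e$. Let $k$ count the edges of $G$ in the
list $xy,xy',x'y,x'y'$, and let $W$ be their total weight, both with multiplicity.
The expectation of $W$ is $8w(G)/n^2$. Since $G$ is regular, $k$ has expectation
$4\delta$ conditional on $e$, and also conditional on $f$. It therefore suffices to
prove that always
\begin{equation}\label{eq:pair}
W\ge\frac{k-4\delta}{4\delta-2}\,(b_e+b_f).
\end{equation}
For $k=4,3,2,1$ the fraction equals $\kappa+1$, $\kappa/2$, $-1$, $-(\kappa/2+2)$,
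respectively. For $k=0$ it is negative and there is nothing to prove.

\case{Case 1} $k=4$. We have $W\ge2(g_e-A_e)$, $W\ge2(g_f-A_f)$ and
$W\ge2(A_e+A_f)$. If $e$ and $f$ are light, average the first two bounds. A heavy
$e$ has $3A_e\ge\bar g_e$, so $(\kappa+1)b_e\le2A_e$. Thus if both are heavy, the
third bound suffices. If $e$ is heavy and $f$ is light, the triangles $xyy'$ and
$x'yy'$ give $W\ge2(\bar g_e-A_f)$. Hence
$$W\ge(g_f-A_f)+\tfrac12(\bar g_e-A_f)+\tfrac12(A_e+A_f)=(\kappa+1)(b_e+b_f).$$

\case{Case 2} $k=3$, say $xy$ is missing. Add the inequalities
$w(xy')+w(x'y')\ge g_e-A_e$, $w(x'y)+w(x'y')\ge g_f-A_f$ and
$w(xy')+w(x'y)\ge A_e+A_f$. This gives $2W\ge g_e+g_f\ge\kappa(b_e+b_f)$.

\case{Case 3} $k=2$. If the two edges are $xy,x'y'$ or $xy',x'y$, then
$W\ge A_e+A_f\ge-b_e-b_f$. Otherwise, by symmetry, they are $xy'$ and $x'y'$. Write
$W=-2m$; we may assume $m>0$. By $(\star)$, the number $m^\ast=\max\{m,\phi_0\}$ is
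at most $(\phi_x+\phi_{x'})/2$ and at most $\phi_f$. By \eqref{eq:cherry} we have
$A_e\ge\bar g_e+2m$, so
$$(\kappa+1)b_e\ge\bar g_e+m.$$
From $W\ge A_e+2p_{y'}$ we get $-p_{y'}\ge\bar g_e/2+2m$. Also
$p_y\le g_f/2+\phi_f$. Hence
$$(\kappa+1)b_f\ge g_f-p_y-p_{y'}\ge(g_f/2-\phi_f)+\bar g_e/2+2m.$$
Add these bounds, using $\bar g_e\ge g(m^\ast)$ and the monotonicity of $g(t)/2-t$:
$$(\kappa+1)(b_e+b_f)\ge2g(m^\ast)-m^\ast+3m\ge(2\kappa-1)m^\ast+3m
\ge(\kappa+1)\,2m.$$

\case{Case 4} $k=1$. By \eqref{eq:b}, $W\ge-(\phi_e+\phi_f)/2\ge-2(b_e+b_f)$.

\smallskip
This proves \eqref{eq:pair} in all cases.
\end{proof}

\begin{lemma}\label{lem:high}
If $\frac23<\delta<\frac34$, then $(\star)$ implies $w(G)\ge0$.
\end{lemma}

\begin{proof}
Here $\kappa<1$. Put $\theta=\frac34-\delta<\frac1{12}$. A \emph{state} consists of
non-negative weights $P(T)$ on the triangles of $G$ and $o(u,v)$ on the ordered
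edges, such that
$$\sum_{T\ni uv}P(T)+o(u,v)+o(v,u)=1\quad(uv\in E(G)),\qquad
\sum_vo(u,v)\le\theta n\quad(u\in V(G)).$$
We call $o(u,v)+o(v,u)$ the \emph{leftover} of $uv$, and say that $u$ \emph{owns}
the part $o(u,v)$.

A state exists. Give the edges of $G$ weight 1 and the non-edges weight
$\theta n/(n-1-d)\le1$, so that all weighted degrees equal $3n/4$. Replace each vertex
by $t$ vertices, for a suitable $t$, and each pair of weight $\lambda$ by a
$\lambda t$-regular bipartite graph. Applying Theorem~\ref{thm:DP} and projecting
gives a fractional triangle decomposition of the weighted graph. Let $P$ be its
restriction to triangles of $G$. In any other triangle, let each edge of $G$ be
owned by an end that meets a non-edge of that triangle. Then no vertex owns more
than its non-edge weight $\theta n$.

In any state, the total leftover $|o|$ is at most $\theta n^2$. So the total triangle
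weight satisfies $|P|\ge(\delta/2-\theta)n^2/3=(\delta-\frac12)n^2/2$, that is,
$\kappa|P|\ge\theta n^2\ge|o|$.

Choose a state maximizing $\sum_TP(T)\max_{v\in T}\phi_v$. For $t\ge\phi_0$, let
$S=\{v:\phi_v>t\}$. Let $a_tn^2$ be the weight of the triangles meeting $S$, and let
$L_tn^2$ be the leftover inside $S$. By $(\star)$,
$$w(G)\ge\phi_0(\kappa|P|-|o|)+n^2\int_{\phi_0}^\infty(2a_t-L_t)\,dt.$$
It remains to show that $2a_t\ge L_t$. Suppose not, and drop the subscript $t$.

Let $|S|=sn$ and $U=V(G)\setminus S$. Let $L'n^2$ and $Bn^2$ be the parts of the
leftover between $S$ and $U$ owned by $S$ and by $U$, respectively. Then
$L+L'\le\theta s$ and $B\le\theta(1-s)$. Summing the degrees in $S$ gives
$$\delta s\le6a+2L+L'+B<5\theta s+\theta(1-s),$$
so $s<\frac14$. Counting the edges between $S$ and $U$ gives
$$s(\delta-s)\le2a+L'+B<\theta s+B,$$
so $s(\frac7{12}-s)<B\le\frac1{12}(1-s)$. Thus $(s-\frac16)(s-\frac12)>0$, whence
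$s<\frac16$ and $B>\frac5{12}s$.

It follows that for some $v\in S$ the set $Q=\{x\in U:o(x,v)>0\}$ has more than
$5n/12$ vertices. Each vertex has at most $n/3$ non-neighbours, so $Q$ spans more
than $5n^2/288$ edges. On the other hand $a<\theta s/2<2/288$, and a triangle meeting
$S$ has at most one edge in $Q$. So some edge $xy$ in $Q$ either has positive
leftover, or lies in a triangle $xyz$ with $z\in U$ and $P(xyz)>0$.

In the first case, add a little weight to the triangle $vxy$, taking it from
$o(x,v)$, $o(y,v)$ and the leftover of $xy$. In the second case, move a little weight
from $xyz$ to $vxy$, from $o(x,v)$ to $o(x,z)$, and from $o(y,v)$ to $o(y,z)$. Either
way we obtain a better state, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:frac}]
If $\delta\ge\frac34$, choose a random triangle according to Theorem~\ref{thm:DP}, and
map $F$ to it by a fixed 3-colouring with randomly permuted colours. So let
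$\delta<\frac34$. If $F$ has $q$ odd cycles, the hypothesis says that
$N\ge(\kappa+3)q$. By the separation theorem, it suffices to show that for every $w$
with $w(G)=0$, some homomorphism from $F$ to $G$ has total weight at most 0.

For $\lambda\ge0$, let $\mu(\lambda)$ be the minimum of $w(T)+\lambda w(e)$ over
triangles $T$ and edges $e$ meeting $T$. Then $\mu$ is concave. Taking $e$ inside $T$
shows that $\mu(\lambda)\le(1+\lambda/3)\mu(0)$. Define $\psi$ on $[-3,\infty)$ by
$\psi(-3)=0$, by $\psi(\lambda)=\mu(\lambda)$ for $\lambda=0$ and for $\lambda\ge2$,
and by linear interpolation elsewhere. Then $\psi$ is concave, and all its slopes are
at least the least edge weight $w_0$.

We claim that $\psi(\kappa)\le0$. Subtracting a constant $c$ from all edge weights
lowers $\psi(\kappa)$ by $c(\kappa+3)$. So it is enough to prove that any weighting
with $\psi(\kappa)=0$ has $w(G)\ge0$. For such a weighting $\mu(0)\ge0$ by concavity.
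If $\kappa\ge2$, put $\phi_0=0$; here $\mu(\kappa)=0$. If $\kappa<2$, put
$\phi_0=\mu(0)/\kappa$; here $\mu(2)=(\kappa-2)\phi_0$. In both cases $(\star)$ holds
with $\phi_v=\max\{\phi_0,-\min_uw(uv)\}$, and Lemmas~\ref{lem:low}
and~\ref{lem:high} prove the claim.

A supporting line at $\kappa$ now gives $\psi(\lambda)\le\sigma(\lambda-\kappa)$ for
all $\lambda\ge-3$, with $\sigma\ge w_0$. Taking $\lambda=-3$ shows that $\sigma\le0$.
Map each even $\ell$-cycle of $F$ onto a lightest edge; its weight is at most
$\sigma\ell$. Map each odd $\ell$-cycle once around a triangle and $\ell-3$ times
along an edge meeting it, with weight $\psi(\ell-3)\le\sigma(\ell-3-\kappa)$. The total
is at most $\sigma(N-(\kappa+3)q)\le0$.
\end{proof}

\section{Pools of short paths: technical lemmas}\label{sec:pool}

In this section $G$ has order $n$ and minimum degree at least $(\frac12+\eps)n$. A
\emph{partial embedding} of $F$ is an injection from some of its positions into
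$V(G)$. The other positions are \emph{vacant}, and the vertices outside the image are
\emph{unused}. Its arcs are the images of the arcs of $F$ with no vacant end.

\begin{lemma}\label{lem:seat}
Let $1/n\ll\gamma\ll\eps$, let $F$ be $\eps$-admissible of order $n$, and let
$U\subseteq V(G)$ with $|U|\le\eps n/2$. Suppose that at most $\gamma n$ disjoint
directed paths on $V(G)$ are given, each with 3 or 4 vertices. Then $F$ has a partial
embedding on at most $10\gamma n$ positions that contains these paths, has its other
arcs on edges of $G$, and has its other vertices outside $U$. The embedded positions
form whole cycles and at most one path. If there is a path, its cycle has at least
$2\sqrt n$ vacant positions.
\end{lemma}

\begin{proof}
A cycle of length $m\ge5$ has room for $\lfloor m/5\rfloor\ge m/9$ of the paths, with
consecutive ones separated by at least one position. Fill such cycles to capacity,
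one after another. If $j>0$ paths are left over for a last cycle, place them on it
separated by single positions. They then form one path with fewer than $5j$ vertices.
Embed this last cycle entirely if fewer than $2\sqrt n$ positions would remain. The
connecting positions are embedded greedily, as each has at most two embedded
neighbours.
\end{proof}

The next lemma gives every colour a pool of short paths whose middle vertices can be
exchanged later.

\begin{lemma}\label{lem:pool}
Let $1/n\ll\beta\ll\gamma\ll\pi\ll\eps$, and let $I$ be a set of at most $n$ colours.
There are an oriented subgraph $X$ of $G$ and, for each $c\in I$, a set of at most
$\gamma n$ disjoint directed paths $pyq$ in $G-X$, called \emph{pool paths}, with the
following properties. No pair of vertices lies in two pool paths. Each vertex lies in
at most $4\gamma n$ pool paths, and $X$ has maximum degree at most $3\pi n$. Moreover:
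\begin{enumerate}[(a)]
\item for every colour and all vertices $x,u,v$ with $u\ne v$, at least $\beta n$ pool
paths $pyq$ of that colour satisfy $px,xq,uy,yv\in X$;
\item if $|I|\ge\sqrt n$, then for all distinct vertices $z,x$, at least $\beta|I|$
colours have two disjoint pool paths $zyq$ and $p'xq'$ with $xq\in X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put each edge into $X$ independently with probability $2\pi$, with a random direction.
An edge at a vertex then has one of three statuses: an in-arc of $X$, an out-arc of
$X$, or not in $X$. Let $\sigma=\pi^2\eps$. Whp the degree bound holds, and any two
vertices have at least $\sigma n$ common neighbours joined to them with any two
prescribed statuses. Fix such an $X$.

For each colour in turn, choose a uniformly random sequence of
$3\lfloor\gamma n\rfloor$ distinct vertices and cut it into triples $(p,y,q)$. Keep a
triple as a pool path if $py$ and $yq$ are edges of $G-X$ and none of its three pairs
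lies in an earlier pool path. Whp each vertex occurs in at most $4\gamma n$ sequences.
While this holds, each vertex lies in at most $8\gamma n$ forbidden pairs.

For (a), choose $y$, then $p$, then $q$. Each must be joined with prescribed statuses
to two vertices already fixed. So each has at least $\sigma n/2$ choices that avoid
forbidden pairs and earlier vertices of the sequence. Given the past, each triple is
therefore suitable with probability at least $(\sigma/2)^3$, and (a) holds whp.

For (b), with probability at least $\gamma^2/2$ the vertex $z$ is first in one triple
and $x$ is second in another. Given this, we choose $q,y,p',q'$ in the same way, and
find that the two triples are suitable with probability at least $(\sigma/2)^4$. Hence
(b) holds whp.
\end{proof}

A pool path of colour $c$ is \emph{intact} in a partial embedding of $F_c$ if both its
arcs are arcs of that embedding.

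\begin{lemma}\label{lem:insert}
In the setting of Lemma~\ref{lem:pool}, let $1/n\ll\eta\ll\beta$, and let
$X_0\subseteq X$ have maximum degree at most $\eta n$. For each $c\in I$, let a partial
embedding of a directed 2-factor $F_c$ of order $n$ be given, with at most $\eta n$
vacancies and at most $\eta n$ pool paths of colour $c$ not intact. Suppose that each
vertex is unused, or occupies a position next to a vacancy, in at most $\eta n$
colours.

Then the partial embeddings can be changed into complete ones so that the only arcs
lost belong to intact pool paths, and the arcs gained are distinct arcs of
$X\setminus X_0$.
\end{lemma}

\begin{proof}
Treat the vacancies one at a time. For a vacancy of colour $c$, take a vertex $x$
unused in that colour. Let $u$ and $v$ be the vertices in the preceding and following
positions; if one of these positions is vacant, name any vertex instead, keeping
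$u\ne v$. Choose an intact pool path $pyq$ as in Lemma~\ref{lem:pool}(a). Put $x$ in the
place of $y$, and put $y$ in the vacancy. The new arcs are among $px,xq,uy,yv$, and
$x$ and $y$ are never moved again in this colour.

Call a vertex \emph{busy} once it has served as $p$, $y$ or $q$ in $\sqrt\eta n$ steps.
We choose $pyq$ to contain no busy vertex, and so that none of the four arcs is used
already or lies in $X_0$. There are at most $\eta n^2$ steps, so at most $3\sqrt\eta n$
vertices are busy. At any vertex, at most $2(\sqrt\eta n+1)+3\eta n\le3\sqrt\eta n$
arcs of $X$ are unavailable. The pool paths of one colour are disjoint, so at most
$2\eta n+3\sqrt\eta n+9\sqrt\eta n<\beta n$ of them are excluded. Hence a choice always
exists.
\end{proof}

\section{An approximate solution}\label{sec:approx}

We first pass from closed walks to cycles. The use of regularity for this purpose is
standard (compare \cite{BDHMM}), but we need to control every vertex.

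\begin{lemma}\label{lem:spread}
Let $1/n\ll1/K\ll\eta,1/L,\eps$. Let $H$ be an $\eps$-admissible 2-regular graph of
order $n$ with no cycle longer than $L$. Let $G$ be a $d$-regular graph of order $n$
with $d\ge(\tau(H)+\eps)n$. Then the embeddings in $G$ of the individual cycles $C$ of
$H$ can be given non-negative weights so that:
\begin{enumerate}[(a)]
\item each embedding of $C$ has weight at most $Kn^{-|C|}$, and together they have
weight at most 1;
\item the \emph{load} of each edge of $G$, that is, the weight of the embeddings using
it, is at most $2/d$;
\item the load of each vertex is between $1-\eta$ and 1.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $1/K\ll\zeta'\ll\zeta\ll\eta,1/L,\eps$, and take a $\zeta'$-regular partition of
$G$ with at least $1/\zeta'$ parts. Call an edge \emph{bad} unless it lies in a regular
pair of density at least $\zeta$. There are at most $\zeta n^2$ bad edges.

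Take the random homomorphism of Theorem~\ref{thm:frac}, under which each edge has load
$2/d$. Discard every cycle whose image uses a bad edge; this loses total edge load at
most $4L\zeta n$. Replace the image of each other cycle by a uniformly random embedding
that sends every position to the same part as before. By the counting lemma, the
resulting probabilities satisfy (a) with $K/2$ in place of $K$. By the same lemma,
each edge of such an embedding is distributed over the edges of its regular pair
within total variation distance $\zeta$ of uniformly. So the edge loads exceed $2/d$ by
at most $\zeta n$ in total. Decrease weights until (b) holds. The deficits
$a(uv)=2/d-\mathrm{load}(uv)$ then sum to at most $5L\zeta n$.

Put $a(x)=\sum_ua(xu)$, so that $x$ has load $1-a(x)/2$. The set
$B=\{x:a(x)>\zeta^{1/3}\}$ has at most $10L\zeta^{2/3}n$ elements. Fix a length
$\ell\ge5$ shared by at least $\eps n/L^2$ cycles of $H$. For $x\in B$, let
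$a'(x)=\sum_{u\notin B}a(xu)\ge\zeta^{1/3}/2$. For each ordered pair of distinct
neighbours $u,v\notin B$ of $x$, take the weight
$$\frac{a(xu)\,a(xv)}{2a'(x)}\le16\zeta^{-1/3}n^{-2}.$$
Share it equally among all embeddings of $\ell$-cycles of $H$ that begin with $u,x,v$
and otherwise avoid $B$. Each $\ell$-cycle has at least $(\eps n)^{\ell-3}$ such
embeddings.

An edge $xu$ with $x\in B$ gains load at most $a(xu)$. The load of $x$ becomes at least
$1-(|B|+1)/d$. With constants depending only on $L$ and $\eps$, an edge outside $B$
gains $O(|B|\zeta^{-1/3}n^{-2})=O(\zeta^{1/3}/n)$, and a cycle of $H$ gains total weight
$O(|B|/n)$. Each new embedding has weight at most $Kn^{-\ell}/2$. Finally, multiply all
weights by $1-\eta/2$. Then (a) and (b) hold, as does the lower bound in (c). The upper
bound in (c) follows from (b).
\end{proof}

\begin{prop}\label{prop:pack}
Let $1/n\ll\nu,\eps$. Let $G$ be a $d$-regular graph of order $n$, and let
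$r\le(1-\nu)d/2$. Let $F_1,\ldots,F_r$ be $\eps$-admissible 2-regular graphs of order
$n$ with $d\ge(\tau(F_c)+\eps)n$ for all $c$. Then $G$ contains edge-disjoint copies of
$F_1,\ldots,F_r$.
\end{prop}

\begin{proof}
Choose $1/n\ll1/K\ll1/L\ll\eta\ll\beta\ll\gamma\ll\pi\ll\nu,\eps$. Cut each cycle of
$F_c$ longer than $L$ into \emph{segments} with between $L/2$ and $L$ positions, and
close each segment into a \emph{marked} cycle. The resulting graph $H_c$ is
$\eps$-admissible, and $\tau(H_c)\le\tau(F_c)+\eps/10$.

Take $X$ and the pool paths from Lemma~\ref{lem:pool}. For each colour in turn, use
Lemma~\ref{lem:seat} to embed some whole cycles of $H_c$ containing its pool paths. In
doing so, use only edges not yet taken, and avoid the at most $10\sqrt\gamma n$ vertices
already used in $\sqrt\gamma n$ colours. Together with $X$, the edges taken form a graph
of maximum degree at most $4\pi n$. Let $G'$ be the rest of $G$.

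Let $V_c$ be the set of vertices unused in colour $c$, and let $H_c'$ be the unembedded
part of $H_c$. By Theorem~\ref{thm:reg}, $G'[V_c]$ has a regular spanning subgraph of
degree $d_c\ge d-\min\{\nu,\eps\}n/10$. Apply Lemma~\ref{lem:spread} to this subgraph
and $H_c'$, with $\eps/2$ and $\eta/20$. Summed over all colours, each edge has load at
most $\sum_c2/d_c\le1$.

Form a hypergraph whose vertices are the edges of $G'$, the pairs $(c,v)$ with
$v\in V_c$, and the cycles of the graphs $H_c'$. Each weighted embedding of a cycle $C$
of colour $c$ gives a hyperedge, consisting of $C$, the edges used, and the pairs
$(c,v)$ used. Pad the hyperedges with private vertices to a common size. All weighted
degrees are at most 1. By Lemma~\ref{lem:spread}(a), all weighted codegrees are
$O(1/n)$. For instance, two edges of $G'$ fix three vertices of the image of $C$, and
there are at most $n^2$ choices of $C$. The other cases are the same.

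Retain each hyperedge independently, with probability $n$ times its weight. Whp the
degrees are at most $\Delta=(1+\eta/20)n$, the codegrees are at most $\Delta^{1/2}$, and
each pair $(c,v)$ has degree at least $(1-\eta/10)n$. Apply Theorem~\ref{thm:EGJ} with
the following weight functions. For each $c$, count the pairs $(c,v)$ in a hyperedge.
For each $v$ lying in at least $\eta n/2$ of the sets $V_c$, count the pairs $(c,v)$
likewise. The matching extends the partial embeddings of the graphs $H_c$
edge-disjointly by whole cycles. Afterwards each colour has at most $\eta n/2$ unused
vertices, and each vertex is unused in at most $\eta n/2$ colours.

From each embedded marked cycle, delete a uniformly random vertex. Regard the remaining
directed path as the image of the corresponding segment without its first position.
This gives partial embeddings of the graphs $F_c$. In each colour, at most $2n/L$
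vertices are deleted, so at most $2n/L$ pool paths are not intact. A given vertex is
deleted, or is next to a deleted vertex, with probability at most $6/L$, independently
for different colours. So whp Lemma~\ref{lem:insert} applies with $X_0=\emptyset$, and
it completes all the copies.
\end{proof}

\section{Selectors and absorption: technical lemmas}\label{sec:abs}

Give each vertex $v$ two \emph{nodes} $v^+$ and $v^-$, and view an arc $uv$ as going
from $u^+$ to $v^-$. For a set $S$ of arcs, let $\partial S$ be the formal sum
$\sum_{uv\in S}(v^--u^+)$. Two sets are \emph{equivalent} if they have the same
$\partial$, that is, the same indegrees and outdegrees. Paths and cycles on nodes may
traverse arcs forwards or backwards. If a path from the node $\xi$ to the node $\xi'$
has forward arcs $S$ and backward arcs $S'$, then $\partial S-\partial S'=\xi'-\xi$.

A \emph{slot} is a directed path $p{\ast}q$ or $p{\ast}{\ast}q$ whose ends are specified
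vertices and whose inner positions are open. A \emph{frame} consists of some colours,
each with a set of slots and a set of \emph{fillers}. Within one colour, all the ends
and fillers are distinct vertices, and there are as many fillers as open positions. A
\emph{filling} assigns, in each colour, the fillers bijectively to the open positions.
The frame \emph{covers} a set $S$ of arcs if some filling uses every arc of $S$ exactly
once, and no other arc.

An \emph{extension} of an oriented graph $H$ is obtained by adding new vertices one at
a time, each joined by single arcs to at most two earlier vertices. Let $\cS$ be a
family of sets of arcs of $H$. A \emph{selector} for $\cS$ is an extension of $H$, with
set of new arcs $W$, together with a frame that covers $W\cup S$ for every $S\in\cS$. We
say that the selector \emph{takes} $S$. Selectors may be attached one after another,
always with new vertices and new colours.

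\begin{lemma}\label{lem:two}
Any two equivalent sets $S_0,S_1$ of arcs of an oriented graph have a selector.
\end{lemma}

\begin{proof}
An arc $px$ common to both sets is dealt with by a new vertex $q$, the arc $xq$, and a
colour with slot $p{\ast}q$ and filler $x$. The remaining arcs split into cycles on
nodes, with forward arcs in $S_0$ and backward arcs in $S_1$. So we may assume that
$S_0$ and $S_1$ are the forward and backward arcs of one cycle.

\case{Case 1} the cycle has length 4, say $S_0=\{zx,z'y\}$ and $S_1=\{zy,z'x\}$. Add
$p_1,p_2$ with arcs to both $x$ and $y$, and add $q_0,q_1,q_2$ with arcs from both.
Consider the slots
$$z{\ast}q_0,\quad p_1{\ast}q_0,\quad p_1{\ast}q_1,\quad p_2{\ast}q_1,\quad
p_2{\ast}q_2,\quad z'{\ast}q_2.$$
For $j=1,2,3$, the $j$th and $(j+3)$th slots form a colour with fillers $x,y$. Filling
the six slots alternately with $x$ and $y$ uses every new arc once. It also uses $S_0$
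if we start with $x$, and $S_1$ if we start with $y$.

\case{Case 2} the cycle has length 6 and six distinct vertices, say
$S_0=\{xy,x's,s'y'\}$ and $S_1=\{x'y',xs,s'y\}$. Add $p,t$ with arcs to both $x$ and
$x'$, and add $q,t'$ with arcs from both $y$ and $y'$. Take one colour with slots
$p{\ast}{\ast}q$, $t{\ast}s$, $s'{\ast}t'$ and fillers $x,x',y,y'$. The filling $pxyq$,
$tx's$, $s'y't'$ uses $S_0$ and the arcs $px,tx',yq,y't'$. The filling $px'y'q$, $txs$,
$s'yt'$ uses $S_1$ and the arcs $px',tx,y'q,yt'$. By Case~1, attach selectors for
$\{px,tx'\},\{px',tx\}$ and for $\{yq,y't'\},\{y'q,yt'\}$. They take the four new arcs
that the filling misses.

\case{Case 3} any other cycle. Join two of its nodes at even distance by a path of
length 2 through a new vertex. This splits the cycle into two cycles, which traverse
the new path in opposite directions. Selectors for these two cycles combine into a
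selector for the original one, since exactly one of them takes each of the two new
arcs. Using nodes at distance 4, we split off 6-cycles until the length is 6. Using
nodes at distance 2, we split off 4-cycles so as to replace the three nodes $v^-$ of a
6-cycle by nodes of new vertices. Cases 1 and 2 then apply.
\end{proof}

\begin{lemma}\label{lem:many}
Any family of pairwise equivalent sets $S_1,\ldots,S_k$ of arcs of an oriented graph
has a selector.
\end{lemma}

\begin{proof}
For each arc $uv\in S_1$ do the following. Add a vertex $a$ with the arc $va$. For
$j=1,\ldots,k$, add vertices $x_j,s_j,t_j$, in this order, with the arcs of
$$M_j=\{ux_j,\ x_ja,\ s_jv,\ vt_j\}\qquad\text{and}\qquad N_j=\{s_jx_j,\ x_jt_j\}.$$
Take a colour with slots $u{\ast}a,s_1{\ast}t_1,\ldots,s_k{\ast}t_k$ and fillers
$v,x_1,\ldots,x_k$. For any $j$, we can put $x_j$ in the first slot, $v$ in
$s_j{\ast}t_j$, and $x_i$ in $s_i{\ast}t_i$ for $i\ne j$. This uses $M_j$ and the sets
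$N_i$ with $i\ne j$. Note that $\partial M_j=\partial N_j+\partial\{uv,va\}$.

Now let $M_j$ and $N_j$ denote the unions over all $uv\in S_1$, and let $P$ be the set
of all the arcs $va$. Then $M_j$ is equivalent to $S_j\cup P\cup N_j$. Attach a selector
for this pair, for each $j$, by Lemma~\ref{lem:two}. To take $S_j$, use the $j$th
fillings above, let the $j$th selector take $S_j\cup P\cup N_j$, and let the $i$th take
$M_i$ for $i\ne j$. Each arc of $P$ and of every $M_i$ and $N_i$ is then used exactly
once.
\end{proof}

We shall link many bounded selectors along the following graph. Let $\Lambda(k,b)$ have
the \emph{points} of $\{1,\ldots,b\}^k$ as vertices, two being adjacent if they differ in
exactly one coordinate. A \emph{cell} is a triangle, or a 4-cycle that changes two
coordinates. With a fixed direction of traversal, a cell is a circulation.

\begin{lemma}\label{lem:cells}
Every integer circulation of size at most $bM$ on $\Lambda(k,b)$ is an integer
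combination of cells with coefficients of absolute value at most $3M$.
\end{lemma}

\begin{proof}
We use induction on $k$, the case $k=0$ being trivial. By Lemma~\ref{lem:flows}(a),
split the circulation into $b$ pieces of size at most $M$. Project the $i$th piece onto
the hyperplane where the last coordinate is $i$. Each edge, its projection, and the
edges joining its ends to their projections bound a cell, or else cancel. As the piece
is a circulation, the joining edges cancel overall. So the piece differs from its
projection by a combination of cells that change the last coordinate. Each such cell
arises from at most three pieces, once from each. Each projection is a circulation of
size at most $bM$ in its own hyperplane, and the induction hypothesis applies to it.
\end{proof}

\begin{prop}\label{prop:omni}
Let $1/n\ll\xi\ll\alpha\ll\eps$, and let $G$ have order $n$ and minimum degree at least
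$(\frac12+\eps)n$. Let $Z$ be an oriented subgraph of $G$ of maximum degree at most
$\xi n$, and let $Z_0\subseteq Z$. Then there are an oriented subgraph $W$ of $G-Z$, of
maximum degree at most $\alpha n$, and a frame with $\lfloor\alpha n\rfloor$ colours and
at most $\alpha n$ slots in each, that covers $W\cup Z'$ for every $Z'\subseteq Z$
equivalent to $Z_0$.
\end{prop}

\begin{proof}
Put $D=\xi n$. All implied constants in this proof are absolute. We first build $W$ as
an abstract extension of $(V(G),Z)$, and then embed it.

\case{Step 1} routing. Let $b=\lceil(2n)^{1/3}\rceil$ and $\Lambda=\Lambda(3,b)$. Map the
points of $\Lambda$ onto the $2n$ nodes of $V(G)$, with at most two points for each node,
and choose one point to represent each node. For $e=uv\in Z$, choose a uniformly random
point, as in the routing scheme of Valiant and Brebner \cite{VB}. Join the
representatives of $u^+$ and $v^-$ to it by changing the coordinates in order. This gives
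a walk $\Gamma_e$ of length at most 6 from the first representative to the second.

A given step that changes coordinate $j$ can be reached from $b^{j-1}$ starting points,
with probability $b^{-j}$ from each. So each edge of $\Lambda$ is used at most $4D/b$
times in expectation, and whp at most $5D/b$ times. Fix such walks. Let $\mathcal C$
consist of $3\lceil5D/b^2\rceil$ copies of every cell. A point lies in $O(b)$ edges and
$O(b^2)$ cells. Hence it occurs $O(D)$ times in the walks $\Gamma_e$ and the members of
$\mathcal C$.

Let $Z'$ be equivalent to $Z_0$, and let $f$ be the indicator function of $Z'$ minus that
of $Z_0$. Then $\sum_ef(e)\Gamma_e$ is a circulation of size at most $5D/b$. By
Lemma~\ref{lem:cells}, we can extend $f$ to $\mathcal C$, with values in $\{0,\pm1\}$, so
that
\begin{equation}\label{eq:zero}
\sum_{e\in Z}f(e)\,\Gamma_e+\sum_{C\in\mathcal C}f(C)\,C=0.
\end{equation}

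\case{Step 2} the network. Create a \emph{station} for each $e\in Z$ and each
$C\in\mathcal C$. For each occurrence of an edge $\lambda$ of $\Lambda$ in $\Gamma_e$ or
$C$, create a further station, called a \emph{junction} of $\lambda$. Join the station of
$e$ or $C$ to this junction by a \emph{link}. For each $\lambda$, also link its junctions
according to the multigraph of Lemma~\ref{lem:flows}(b). Every station is in $O(1)$
links.

Let the ends of $\lambda$, in its fixed direction, map to the nodes $\chi$ and $\chi'$.
Realize each link at a junction of $\lambda$ by two \emph{wires}. A wire is a path on
nodes from $\chi$ to $\chi'$, closed if $\chi=\chi'$, whose inner nodes belong to distinct
new vertices. Its length is 3 or 4, as the signs of $\chi$ and $\chi'$ require. For
$t\in\{0,\pm1\}$, say that the link \emph{delivers} $t$ to one of its stations, and $-t$
to the other, if its arcs are shared as follows. The first station holds the forward
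arcs of $1+t$ wires and the backward arcs of the remaining $1-t$ wires, and the second
station holds all the other arcs. Compared with $t=0$, this changes $\partial$ by
$t(\chi'-\chi)$ at the first station and by $-t(\chi'-\chi)$ at the second.

In the \emph{default} position every link delivers 0, and the station of $e$ also holds
$e$ if $e\in Z_0$. At each station, consider the oriented graph formed by the wires of its
links, together with $e$ if it is the station of $e$. By Lemma~\ref{lem:many}, attach a
selector for all its arc sets that are equivalent to the default one. These oriented graphs
have bounded size, and hence so do the selectors. Let $W$ consist of all the wires and
all the new arcs of the selectors.

Given $Z'$, let the station of $e$ hold $e$ exactly when $e\in Z'$. For an occurrence of
$\lambda$ in $\Gamma_e$, let its link deliver $f(e)$ to the junction if $\lambda$ is
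traversed in its fixed direction, and $-f(e)$ otherwise. Treat each $C\in\mathcal C$ in
the same way. At the station of $e$, the links change $\partial$ by
$-f(e)\partial\{e\}$, which cancels the change due to $e$ itself. At the station of $C$
they change it by 0. By \eqref{eq:zero}, the amounts delivered to the junctions of
$\lambda$ sum to zero. So by Lemma~\ref{lem:flows}(b), the links among these junctions
can be set so that each junction receives 0 in total. Every station now holds a set
equivalent to its default set, and its selector takes that set. Thus the combined frame
covers $W\cup Z'$.

\case{Step 3} embedding. Each vertex of $G$ belongs to $O(D)$ stations, where a station
now includes its wires and its selector. There are $O(\xi n^2)$ new vertices, each of
bounded degree and in at most two stations. Map them into $V(G)$ in the order of their
creation, injectively on each station, so that distinct arcs go to distinct edges of
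$G-Z$. Avoid vertices that have already received $\sqrt\xi n$ new vertices; there are
$O(\sqrt\xi n)$ of these. Then each vertex meets only $O(\sqrt\xi n)$ used edges. A new
vertex has at most two earlier neighbours, and their images have $2\eps n$ common
neighbours, so an image can always be found.

Finally, each abstract colour has $O(1)$ vertices, each vertex of $G$ now lies in
$O(\sqrt\xi n)$ abstract colours, and there are $O(\xi n^2)$ abstract colours in all. So
we can merge them greedily into $\lfloor\alpha n\rfloor$ colours, each made of at most
$\sqrt\xi n+1$ pairwise disjoint abstract ones. The merged frame still covers every
$W\cup Z'$.
\end{proof}

\section{Main results}\label{sec:main}

We now combine the pools and the selectors into an absorber.

\begin{prop}\label{prop:absorb}
Let $1/n\ll\eta\ll\alpha\ll\eps$, and put $a=2\lfloor\alpha n\rfloor$ and
$\rho=\lfloor\eta n\rfloor$. Let $G$ be a $d$-regular graph of order $n$. Let
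$F_1,\ldots,F_a$ be $\eps$-admissible directed 2-factors of order $n$, without 2-cycles,
with $d\ge(\tau(F_c)+\eps)n$ for all $c$.

Then $G$ has an $(a-\rho)$-regular oriented spanning subgraph $A$ with the following
property. For every $\rho$-regular spanning subdigraph $R$ of $(G-A)^\ast$, the digraph
$A\cup R$ decomposes into copies of $F_1,\ldots,F_a$.
\end{prop}

\begin{proof}
Choose $\eta\ll\beta\ll\gamma\ll\pi\ll\alpha$, and split the colours into two halves
$I_1$ and $I_2$. Apply Lemma~\ref{lem:pool} to $I_1$, and let $Y$ be the set of arcs of
the pool paths. By Dirac's theorem, let $R_0$ be a union of $\rho$ edge-disjoint directed
Hamilton cycles of $G-X-Y$. Apply Proposition~\ref{prop:omni}, with the colours $I_2$, to
$$Z=X\cup Y\cup R_0\qquad\text{and}\qquad Z_0=X\cup R_0.$$
This gives $W$ and a frame. Fix a filling that covers $W\cup Z_0$. Each colour now has at
most $\alpha n$ disjoint short paths: its pool paths or its filled slots.

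\case{Step 1} completing the factors. We extend the paths of each colour $c$ in turn to
a copy of $F_c$, using edges outside $Z\cup W$ that have not been used before. The graph
$G'$ of such edges always has degrees between $d-10\alpha n$ and $d$. Apply
Lemma~\ref{lem:seat} in $G'$, using at most $10\alpha n$ vertices.

Suppose that only whole cycles were embedded. By Theorem~\ref{thm:reg}, the subgraph of
$G'$ on the unused vertices has a regular spanning subgraph of degree at least
$d-\eps n/10$. Proposition~\ref{prop:pack}, with $r=1$ and $\eps/2$, embeds the rest of
$F_c$ in it.

Suppose instead that a path from $u$ to $v$ was also embedded. Set aside a random set $Q$
of $\lceil\sqrt n\rceil$ unused vertices. Whp every vertex has at least
$(1+\eps)|Q|/2$ neighbours in $Q$ in $G'$. Replace the vacant part of the unfinished
cycle by a cycle $C$ with $|Q|$ fewer positions. Embed $C$ and the other vacant cycles on
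the unused vertices outside $Q$, as before. Delete an arc of $C$ to get a path from $u'$
to $v'$. Join $v$ to $u'$ through a common neighbour in $Q$. The rest of $Q$ induces a
Hamilton-connected graph by Ore's theorem, so we can join $v'$ to $u$ through all of it.
This completes $F_c$.

Let $B$ be the set of arcs added in this step, and put $A=B\cup W\cup X\cup Y$. The $a$
factors just built decompose $A\cup R_0$, so $A$ is $(a-\rho)$-regular. No arc of $B$ of
colour $c\in I_2$ meets a filler of that colour. Hence every filling of the frame,
together with $B$, gives copies of the factors $F_c$ with $c\in I_2$.

\case{Step 2} placing $R$. Treat the arcs $zx$ of $R$ one at a time. Choose a colour in
$I_1$ with intact pool paths $zyq$ and $p'xq'$ as in Lemma~\ref{lem:pool}(b), such that
the arc $xq\in X$ has not been used. Move $x$ to the position of $y$. This brings in the
arcs $zx$ and $xq$, makes $y$ unused, and leaves a vacancy between $p'$ and $q'$.

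Call a colour \emph{busy} once it has been chosen $\sqrt\eta n$ times. Call a vertex busy
once it has served $\sqrt\eta n$ times as $y$, $q$, $p'$ or $q'$. We avoid busy colours,
and busy vertices in these four roles. Then each vertex takes part in at most
$2\sqrt\eta n$ moves. At most $\sqrt\eta n$ colours and $4\sqrt\eta n$ vertices are busy.
No pair lies in two pool paths, so for fixed $z$ and $x$ each of $y,q,p',q'$ determines
the colour. Consequently, busy colours and vertices exclude at most $17\sqrt\eta n$
colours. Pool paths that are no longer intact exclude at most $4\sqrt\eta n$, and used
arcs $xq$ exclude at most $2\sqrt\eta n$. The total is less than $\beta|I_1|$, so a choice
always exists.

Now apply Lemma~\ref{lem:insert}, with $4\sqrt\eta$ in place of $\eta$, and with $X_0$ the
set of arcs $xq$ used. We obtain arc-disjoint copies of the factors $F_c$ with $c\in I_1$.
Besides their arcs in $B$, they use exactly $R\cup U$, for some $U\subseteq X\cup Y$.

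\case{Step 3} absorbing the rest. Each colour in $I_1$ is still a directed 2-factor with
the same arcs in $B$. Hence $\partial R+\partial U=\partial Y$. As $R$ and $R_0$ are both
$\rho$-regular, the set $Z'=(X\cup Y)\setminus U$ satisfies
$$\partial Z'=\partial X+\partial R=\partial X+\partial R_0=\partial Z_0.$$
So the frame covers $W\cup Z'$. The corresponding filling gives the factors $F_c$ with
$c\in I_2$, and completes the decomposition of $A\cup R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $1/n\ll\eta\ll\alpha\ll\eps$, and take $A$ from Proposition~\ref{prop:absorb} for
$F_1,\ldots,F_a$. The graph $G-A$ is regular of degree $d-2a+2\rho\ge d-\eps n/2$. By
Proposition~\ref{prop:pack}, with $\nu=\eta$ and $\eps/2$, it contains edge-disjoint
copies of the other $d/2-a$ factors. The remaining edges form a $2\rho$-regular graph. An
Eulerian orientation $R$ of it is $\rho$-regular, so $A\cup R$ decomposes into copies of
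$F_1,\ldots,F_a$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:directed}]
If $d$ is even, apply Theorem~\ref{thm:main} and direct each factor in both ways.

Let $d$ be odd, and take $A$ from Proposition~\ref{prop:absorb} for $a$ copies of $F$. By
Proposition~\ref{prop:pack}, the graph $G-A$ contains $(d-2a+1)/2$ edge-disjoint copies of
the underlying graph of $F$. Direct one of them in one way and all the others in both
ways. This gives $d-2a$ copies of $F$. The remaining arcs of $(G-A)^\ast$ form a
$2\rho$-regular digraph, which by K\"onig's theorem splits into $\rho$-regular digraphs
$R_1$ and $R_2$.

Write $\bar D$ for the reverse of a digraph $D$. Both $A\cup R_1$ and $A\cup\bar R_2$
decompose into copies of $F$. Since $\bar F\cong F$, so does $\bar A\cup R_2$. These
decompositions use all the remaining arcs of $G^\ast$.
\end{proof}

\section{Conclusion}

We have shown that $\frac{n^2}{2(n-q)}$ is the asymptotic degree threshold for the
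Oberwolfach problem, and for its directed form in symmetric digraphs without 2-cycles,
whenever a positive proportion of the guests sit at tables of size at least 5.

Our results do not cover 2-factors that consist almost entirely of 3-cycles and 4-cycles.
Theorem~\ref{thm:frac} still solves the fractional problem for them. However,
Proposition~\ref{prop:C4} shows that parity can then raise the true threshold, and it
would be interesting to describe all such obstructions. Our proof uses the regularity
lemma, so $n_0$ is very large, and the Oberwolfach problem for every order remains open.

Two further questions suggest themselves. The first is whether the term $\eps n$ can be
replaced by a constant when all cycles have length at least 5, as Theorem~\ref{thm:ham}
shows it can for one table. The second is to find the threshold for regular digraphs that
are not symmetric. There a cycle can no longer be folded onto an edge, so a different
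fractional theorem will be needed.

\end{document}
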